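\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{{\bar{\partial}}}
\newcommand{\p}{{\partial}}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal \L ojasiewicz inequalities for maps of the 2-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

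\begin{abstract}
We determine the optimal \L ojasiewicz inequality for maps $u\in W^{2,2}(S^2,S^2)$ at every critical energy level and in every homotopy class. Near the level $4\pi n$, where $n=|\deg u|+2q$ and $q\ge2$, it reads
\[
|E(u)-4\pi n|\le C\,\|\T(u)\|_{L^2}^{\frac{2q}{2q-1}}.
\]
For $q=1$ the exponent is $2$ and one logarithmic factor is needed. Nothing is assumed about the way $u$ concentrates. It follows that every Struwe solution of harmonic map flow $S^2\to S^2$ has finite length in $L^2$ and converges at an explicit rate as $t\to\infty$, even if the limit is constant. The proof writes $u$ as the sum of two approximate surfaces of constant mean curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main result}
For a map $u:S^2\to S^2\subset\R^3$ between unit spheres, the Dirichlet energy and the tension field are
\[
E(u)=\frac12\int_{S^2}|du|^2\,dV,\qquad \T(u)=\Delta u+|du|^2u .
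\]
If $\T(u)=0$, then $u$ is holomorphic or antiholomorphic and $E(u)=4\pi|\deg u|$. A sequence of maps with bounded energy and with tension tending to zero in $L^2$ subconverges to a bubble tree of such maps, without loss of energy \cite{dingtian,qing}. Maps of bounded energy and small tension therefore have energy close to $4\pi\Z$. A \emph{\L ojasiewicz inequality}
\begin{equation}\label{introloj}
\dist(E(u),4\pi\Z)\le C\|\T(u)\|^\alpha,\qquad \|\cdot\|=\|\cdot\|_{L^2(S^2)},
\end{equation}
measures how close. The exponent matters: Simon's argument \cite{simon} for convergence of the gradient flow requires $\alpha>1$.

Topping proved \eqref{introloj} with $\alpha=2$ for maps of nearly minimal energy in their homotopy class \cite{toppingrigidity}, and then near bubble trees in which the two orientations meet in a nondegenerate way \cite{toppingannals}. He also showed that $\alpha=2$ fails in general \cite{toppingzero}. Arbitrary bubble trees were treated by Waldron \cite[Theorem 1.1]{waldron}. For $E(u)\le4\pi k$ he obtained $\alpha=1$, and he obtained some $\alpha=\alpha(k)>1$ under a further hypothesis which makes the body map nonconstant. This leaves two questions: whether $\alpha>1$ holds with no such hypothesis, and what the best exponent is.

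We answer both. The best exponent depends only on the integer
\begin{equation}\label{qdef}
q(u)=\text{the integer nearest to }\ \frac{E(u)-4\pi|\deg u|}{8\pi},
\end{equation}
with ties rounded down. Near a bubble tree, $q$ is the total unsigned degree of the components having the minority orientation. We show that for $q\ge2$ the inequality \eqref{introloj} always holds with $\alpha=\frac{2q}{2q-1}$, and with no larger exponent. We also find the exact form of the inequality for $q=1$.

\subsection{Related work}
Apart from \cite{waldron}, the closest result is that of Rupflin \cite[Corollary 1.6]{rupflinlow}. It gives an exponent $\alpha>1$ when one bubble is attached to an oppositely oriented body map, and it applies to more general targets. Inequalities with logarithmic corrections near one bubble on a constant body map were proved by Malchiodi, Rupflin, and Sharp \cite{mrs} for the $H$-functional and by Rupflin \cite{rupflinsimple} for the Dirichlet energy.

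Weighted versions of \eqref{introloj} have been applied to finite-time singularities of the flow by Waldron \cite{waldronweighted} and, for isolated bubbles in analytic targets, by Rupflin, Waldron, and Woodward \cite{rww}. At infinite time, uniqueness of the limit of a flow $S^2\to S^2$ was known under Topping's hypotheses \cite{toppingrigidity,toppingannals}, and when some subsequential limit is nonconstant \cite{waldron}.

\subsection{\L ojasiewicz inequalities}
Define increasing functions on $[0,\infty)$, vanishing at $0$, by
\[
\omega_0(t)=t^2,\qquad \omega_1(t)=t^2\log\Big(e+\frac1t\Big),\qquad \omega_q(t)=t^{\frac{2q}{2q-1}}\quad(q\ge2).
\]
We write $\bar f$ for the mean of a function $f$ over $S^2$.

\begin{thm}\label{thm:loj}
Let $k\in\N$ and let $u\in W^{2,2}(S^2,S^2)$ satisfy $E(u)\le4\pi k$. Put $q=q(u)$ and $n=|\deg u|+2q$.

\smallskip\noindent
(a) There is a constant $C$, depending only on $k$, such that
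\[
|E(u)-4\pi n|\le C\,\omega_q(\|\T(u)\|).
\]

\noindent
(b) If $q\ge2$ and $\|u-\bar u\|\ge\kappa>0$, then
\[
|E(u)-4\pi n|\le C_\kappa\|\T(u)\|^{1+\frac1q},
\]
where $C_\kappa$ depends only on $k$ and $\kappa$.
\end{thm}

The case $q=0$ of (a) is Topping's theorem \cite{toppingrigidity}. Part (b) is the gain available when the body map is nonconstant; we make no claim that it is optimal. Part (a) is optimal in every case:

\begin{thm}\label{thm:sharp}
Let $q\ge0$ and $j$ be integers, and put $n=|j|+2q$. There exist $c>0$ and smooth maps $u_i:S^2\to S^2$ of degree $j$ such that $E(u_i)\to4\pi n$, $0<\|\T(u_i)\|\to0$, and
\[
|E(u_i)-4\pi n|\ge c\,\omega_q(\|\T(u_i)\|).
\]
\end{thm}

Since $2q\le k$, Theorem \ref{thm:loj}(a) has the following consequence.

\begin{cor}\label{cor:loj}
Let $k\ge3$. Every $u\in W^{2,2}(S^2,S^2)$ with $E(u)\le4\pi k$ satisfies \eqref{introloj} with $\alpha=\frac{k}{k-1}$ and $C=C(k)$.
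\end{cor}

\subsection{Applications to harmonic map flow}
Struwe \cite{struwe} constructed a global weak solution of $\p_tu=\T(u)$ for any initial map in $W^{1,2}$. It is continuous in $L^2$, has nonincreasing energy, and is smooth for $t>0$ apart from finitely many points of spacetime.

\begin{thm}\label{thm:flow}
Let $k\ge3$, and let $u(t):S^2\to S^2$ be any Struwe solution with $E(u(0))\le4\pi k$.

\smallskip\noindent
(a) For all $0\le t_1\le t_2<\infty$,
\[
\int_{t_1}^{t_2}\|\p_tu\|\,dt\le C(k)\big(E(u(t_1))-E(u(t_2))\big)^{1/k}.
\]

\noindent
(b) There exist a harmonic map $u_\infty$, possibly constant, finitely many points $z_j\in S^2$, and positive integers $n_j$, such that
\[
\tfrac12|du(t)|^2dV\rightharpoonup\tfrac12|du_\infty|^2dV+4\pi\sum n_j\delta_{z_j}\qquad\text{as }t\to\infty .
\]
The integer $q=q(u(t))$ is eventually constant. There is $c>0$ such that for all $\Omega\Subset S^2\setminus\{z_j\}$ and $l\in\N$,
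\[
\|u(t)-u_\infty\|+\|u(t)-u_\infty\|_{C^l(\Omega)}=
\begin{cases}
O(e^{-ct})&q=0,\\
O(e^{-c\sqrt t})&q=1,\\
O\big(t^{-\frac1{2q-2}}\big)&q\ge2.
\end{cases}
\]
\end{thm}

\subsection{Idea of proof}
As in \cite{waldron}, we combine a pre-\L ojasiewicz estimate, based on Topping's repulsion estimate \cite{toppingannals}, with polynomial lower bounds on the energy density. We obtain both by global arguments, with no bubble-tree decomposition.

For a harmonic map to $S^2$, the holomorphic and antiholomorphic parts of $du$ are closed $\R^3$-valued 1-forms. Their primitives are Bonnet's two parallel surfaces of constant mean curvature (see \cite{helein}). For a general map we take approximate primitives $F$ and $G$, with $u=F+G$. Roughly, $F$ traces a unit sphere on each holomorphic bubble and stands still on each antiholomorphic one, while $G$ does the opposite. In \S\ref{sec:preloj}, a degree computation gives
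\begin{equation}\label{idea1}
|E(u)-4\pi n|\le C\|\T(u)\|\Big(\|\T(u)\|+\min\{\|F-\bar F\|,\|G-\bar G\|\}\Big).
\end{equation}

Suppose that $\deg u\ge0$. Then $G$ has area about $4\pi q$ and mean curvature about one, so the Li--Yau inequality \cite{liyau} suggests that it takes each value at most $q$ times. In \S\ref{sec:potentials} we combine the differential form of that inequality (compare \cite{simonwillmore}) with Jensen's formula, to show that $G$ cannot be flat to order higher than $q$. By repulsion, $F$ can move only where $G$ is nearly stationary. For $q\ge3$ this leads to
\begin{equation}\label{idea2}
\|F-\bar F\|^{q-1}\|G-\bar G\|^q\le C\|\T(u)\|,
\end{equation}
and \eqref{idea1}--\eqref{idea2} give the exponent $1+\frac1{2q-1}$. The borderline cases $q=1,2$ need further arguments, which occupy \S\ref{sec:borderline}.

\section{Preliminaries}

\subsection{Conventions and standard inequalities}\label{ss:conventions}
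Until \S\ref{sec:main}, $u:S^2\to S^2$ is a smooth map with
\begin{equation}\label{standing}
E(u)\le4\pi k,\qquad \|\T(u)\|\le\delta,\qquad 0<\delta\le\delta_0.
\end{equation}
We write $\T=\T(u)$ and $\ell=\log(1/\delta)$. The positive constants $C,c,\delta_0$ depend only on $k$, and $\delta_0$ will be decreased finitely many times.

Distances and diameters on $S^2$ are chordal, so the cap $D_r(x)=\{y\in S^2:|x-y|<r\}$ has area $\pi r^2$ for $r\le2$. Open balls in $\R^3$ are written $B_r(a)$. The area of a set $A\subset S^2$ is $|A|$. We use the Lorentz norms and the Riesz potential
\[
\|f\|_{2,\infty}=\sup_A|A|^{-\frac12}\!\int_A|f|,\qquad
\|f\|_{2,1}=\int_0^\infty|\{|f|>s\}|^{\frac12}ds,\qquad
If(x)=\int\frac{|f(y)|}{|x-y|}\,dV_y,
\]
which satisfy
\begin{equation}\label{lorentz}
\int|f_1f_2|\le\|f_1\|_{2,1}\|f_2\|_{2,\infty},\qquad \|If\|_{2,\infty}\le C\|f\|_{L^1},\qquad \sup If\le C\|f\|_{2,1}.
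\end{equation}
For functions $f$ and 1-forms $\alpha$ on $S^2$, we have the Sobolev and Hodge estimates
\begin{equation}\label{sobolev}
\|f-\bar f\|\le C\|df\|_{L^1},\qquad \|\alpha\|_{W^{1,2}}\le C(\|d\alpha\|+\|\dv\alpha\|),
\end{equation}
and Trudinger's inequality in the forms
\begin{equation}\label{trudinger}
\|\alpha\|_{L^s}\le C\sqrt s\,\|\alpha\|_{W^{1,2}}\quad(s\ge2),\qquad |\{|f-\bar f|\ge t\}|\le Ce^{-ct^2/\|df\|^2}.
\end{equation}
We also use the Lorentz-space form of Wente's inequality (see \cite{clms} and \cite[Chapter 3]{helein}):
\begin{equation}\label{wente}
\Delta\varphi=*(df_1\wedge df_2)\quad\Longrightarrow\quad\|d\varphi\|_{2,1}\le C\|df_1\|\|df_2\|.
\end{equation}
Finally, let $g(x,y)=\log\frac{2}{|x-y|}\ge0$. Then $|d_yg|\le|x-y|^{-1}$ and $\Delta_yg=\frac12-2\pi\delta_x$, so
\begin{equation}\label{green}
f(x)-\bar f=-\frac1{2\pi}\int g(x,y)\Delta f(y)\,dV_y.
\end{equation}

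\subsection{The splitting of $du$}
Subscripts $1,2$ denote components in an oriented orthonormal frame. Write $du=P+Q$, where the $\R^3$-valued 1-forms $P$ and $Q$ are given by
\[
P_1=\tfrac12(u_1-u\times u_2),\quad P_2=u\times P_1,\qquad
Q_1=\tfrac12(u_1+u\times u_2),\quad Q_2=-u\times Q_1.
\]
The holomorphic and antiholomorphic energy densities are $e_\p=\frac12|P|^2$ and $e_\dbar=\frac12|Q|^2$. Their integrals over $A$ are $E_\p(A)$ and $E_\dbar(A)$, and we omit $A$ when $A=S^2$. From the definitions,
\begin{equation}\label{algebra}
\LA P,Q\RA=0,\qquad P_1\times P_2=e_\p u,\qquad u_1\times u_2=(e_\p-e_\dbar)u.
\end{equation}
Hence $E(u)=E_\p+E_\dbar$ and $E_\p-E_\dbar=4\pi\deg u$. Differentiating gives $\dv P=\frac12\Delta u-u_1\times u_2$ and $*dP=\frac12u\times\Delta u$, so that
\begin{equation}\label{divcurl}
\dv P=\tfrac12\T-2e_\p u,\qquad \dv Q=\tfrac12\T-2e_\dbar u,\qquad {*dP}=-{*dQ}=\tfrac12u\times\T.
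\end{equation}

The next lemma is the weak-type form of Topping's repulsion estimate \cite[Lemma 2.5]{toppingannals}.

\begin{lemma}\label{lemma:repulsion}
For every measurable $A\subset S^2$,
\[
\int_A(|P|+\delta)(|Q|+\delta)\le C\delta|A|^{1/2}.
\]
\end{lemma}
\begin{proof}
Only the term $|P||Q|$ needs attention. In a stereographic coordinate $z$ the metric is $\sigma^2|dz|^2$, with $\sigma=2/(1+|z|^2)$. The Hopf differential $\Phi=u_z\cdot u_z$ satisfies
\begin{equation}\label{hopf}
|\Phi|=\tfrac12\sigma^2|P||Q|,\qquad \Phi_{\bar z}=\tfrac12\sigma^2\,\T\cdot u_z .
\end{equation}
Thus $\|\Phi_{\bar z}\|_{L^1(\C)}\le C\delta$. Since $\Phi$ vanishes at infinity, it is the convolution of $\Phi_{\bar z}$ with $\frac1{\pi z}\in L^{2,\infty}(\C)$. This proves the estimate on the hemisphere $|z|\le1$. The opposite chart covers the other hemisphere.
\end{proof}

\subsection{The two potentials}
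We choose primitives of $P$ and $Q$ whose error is small in $L^\infty$. The duality argument used for this can be found in Bourgain--Brezis \cite{bb}.

\begin{lemma}\label{lemma:potentials}
There exist smooth maps $F,G:S^2\to\R^3$ and a 1-form $\xi$ with
\[
u=F+G,\qquad dF=P-\xi,\qquad dG=Q+\xi,\qquad \sup|\xi|\le C\delta.
\]
Moreover,
\begin{equation}\label{Hsystem}
\|\dv P+2F_1\times F_2\|\le C\delta
\end{equation}
and
\begin{equation}\label{bounded}
\|P\|_{2,1}+\sup|F-\bar F|+\sup|G-\bar G|\le C.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{divcurl} and \eqref{sobolev}, for each smooth function $\varphi$,
\[
\Big|\int P\wedge d\varphi\Big|=\Big|\int(\varphi-\bar\varphi)\,dP\Big|\le C\delta\|d\varphi\|_{L^1}.
\]
The Hahn--Banach theorem provides $\xi$ with $\|\xi\|_{L^\infty}\le C\delta$ such that $P-\xi$ is weakly closed. Hence $P-\xi=dF$ with $F$ Lipschitz. Averaging over rotations close to the identity makes $F$ smooth, and preserves a bound $|P-dF|\le C\delta$ because $P$ is continuous. Redefine $\xi=P-dF$ and put $G=u-F$.

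By \eqref{algebra}, $F_1\times F_2=e_\p u+O(\delta|P|+\delta^2)$, which gives \eqref{Hsystem}. Solve $\Delta\varphi=-2F_1\times F_2$. Then $\|d\varphi\|_{2,1}\le C$ by \eqref{wente}, and $\|P-d\varphi\|_{W^{1,2}}\le C\delta$ by \eqref{sobolev}. So $P$ and $dF$ are bounded in $L^{2,1}$. Finally $|F-\bar F|\le CI(dF)\le C$ by \eqref{green} and \eqref{lorentz}, and the bound on $G$ follows.
\end{proof}

Replacing $u$ by $-u$ replaces $(P,Q,F,G)$ by $(-Q,-P,-G,-F)$. Each estimate below therefore has a counterpart with the two orientations exchanged.

\section{Pre-\L ojasiewicz estimates}\label{sec:preloj}

In this section we prove \eqref{idea1}. We begin with a differential inequality which will also be the basis of \S\ref{sec:potentials}.

\subsection{A Li--Yau inequality with error terms}

\begin{lemma}\label{lemma:liyau}
Let $a\in\R^3$, let $h$ be a smooth positive function on $S^2$, and put
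\[
R=\sqrt{|G-a|^2+h^2},\qquad\phi=\log R,\qquad \mathcal E=\frac{|\T|}h+\frac{\delta^2+\delta|dh|}{h^2}.
\]
Then $d\phi=\theta+X$ for smooth 1-forms $\theta$ and $X$ with $|X|\le C\delta/h$ and
\begin{equation}\label{liyau}
\dv\theta\ge-\frac12e_\dbar+\frac{h^2}{R^2}\Delta\log h-C\mathcal E.
\end{equation}
If $h$ is constant, the term $e_\dbar h^2/R^4$ may be added on the right. If $\Delta\log h\ge-1$, then
\begin{equation}\label{liyauL1}
\|\phi-\bar\phi\|_{L^1}\le C\big(1+\|\mathcal E\|_{L^1}+\|\delta/h\|_{L^1}\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $Y=G-a$, $\theta=(Y\cdot Q+h\,dh)/R^2$, and $X=Y\cdot\xi/R^2$. Abbreviate
\[
A=\sqrt{e_\dbar},\qquad B=|dh|,\qquad \nu=Y\cdot u,\qquad y=|Y-\nu u|.
\]
Since $Q_1,Q_2$ are orthogonal vectors of length $A$ in $u^\perp$, we have $|Y\cdot Q|=Ay$. Hence $|\theta|\le(Ay+Bh)/R^2\le(A+B)/R$. By \eqref{divcurl},
\[
\dv\theta=\frac{2A^2+2B^2-2A^2\nu+h^2\Delta\log h}{R^2}-2|\theta|^2
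+\frac{\LA\xi,Q\RA+\frac12Y\cdot\T}{R^2}-2\LA\theta,X\RA .
\]
We insert the relations
\[
(A^2+B^2)R^2-(Ay+Bh)^2=(A^2+B^2)\nu^2+(Ah-By)^2,\qquad \frac{\nu^2}{R^4}-\frac\nu{R^2}\ge-\frac14,
\]
to obtain
\[
\dv\theta\ge-\frac{A^2}2+\frac{2(Ah-By)^2}{R^4}+\frac{h^2}{R^2}\Delta\log h-\frac{|\T|}{2h}-C\delta\,\frac{A+B}{R^2}.
\]
Since $Ah\le|Ah-By|+BR$, the last term satisfies
\[
C\delta\,\frac{A+B}{R^2}\le\frac{(Ah-By)^2}{R^4}+C'\,\frac{\delta^2+\delta B}{h^2}.
\]
This proves \eqref{liyau} with the extra term $(Ah-By)^2/R^4$, which equals $e_\dbar h^2/R^4$ if $h$ is constant.

Because $\dv\theta$ has integral zero, its $L^1$ norm is twice that of its negative part. So \eqref{liyauL1} follows from \eqref{liyau} and \eqref{green}, with $\Delta\phi=\dv\theta+\dv X$.
\end{proof}

\begin{cor}\label{cor:area}
For $a\in\R^3$ and $s\ge\delta$, we have $\int_{\{|G-a|\le s\}}|dG|^2\le Cs^2$. The same holds for $F$.
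\end{cor}
\begin{proof}
Take $h=s$ and integrate \eqref{liyau}, with the extra term, to get $\int e_\dbar s^2/R^4\le C$.
\end{proof}

\subsection{Centers of the holomorphic bubbles}
For a Lipschitz map $v:S^2\to\R^3$, let
\[
\A(v)=|v|^{-3}\,v\cdot(v_1\times v_2)
\]
be the Jacobian of $v/|v|$, where this is defined. The following is a Sobolev inequality on the surface $F$, in the spirit of Michael--Simon \cite{michaelsimon}.

\begin{lemma}\label{lemma:ms}
There exists $\eps_0>0$, depending only on $k$, as follows. Let $\chi\ge0$ be a Lipschitz function on $\R^3$ which vanishes outside a ball $B_{1/4}(a)$, and let $\Omega=\{\chi(G)>0\}$. If $E_\p(\Omega)\le\eps_0$, then
\[
\|\chi(G)P\|\le C\delta\Lip(\chi)\,|\Omega|^{1/2}.
\]
\end{lemma}
\begin{proof}
By mollifying $(\chi-\eps)_+$ and letting $\eps\to0$, we may assume that $\chi$ is smooth. On $\Omega$, the map $v=F+a$ satisfies $|v-u|\le\frac14$, so
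\begin{equation}\label{ms:jac}
c\,e_\p-C\delta^2\le\A(v)\le Ce_\p+C\delta^2 .
\end{equation}
Let $t>0$ be a regular value of $\chi(G)$, and put $\Omega_t=\{\chi(G)>t\}$. A short closed curve in $S^2$ can be coned off with area at most a constant times the square of its length. Doing this for each boundary curve of $v/|v|:\Omega_t\to S^2$ produces a map from a closed surface, which has an integer degree. Hence
\[
\dist\Big(\int_{\Omega_t}\A(v),\,4\pi\Z\Big)\le C\Big(\int_{\p\Omega_t}|dF|\Big)^2,
\]
an inequality which is trivial if the curves are not short. For $\eps_0$ and $\delta_0$ small, \eqref{ms:jac} shows that the nearest point of $4\pi\Z$ is $0$. Therefore
\[
\|P\|_{L^2(\Omega_t)}\le C\int_{\p\Omega_t}|dF|+C\delta|\Omega|^{1/2}.
\]
Integrate over $0<t<\sup\chi\le\Lip(\chi)$. Minkowski's inequality and the coarea formula give
\[
\|\chi(G)P\|\le C\Lip(\chi)\Big(\int_\Omega|dF||dG|+\delta|\Omega|^{1/2}\Big),
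\]
and Lemma \ref{lemma:repulsion} completes the proof.
\end{proof}

\begin{prop}\label{prop:centers}
There is a set $Z\subset\R^3$ with at most $C$ elements, containing $\bar G$, such that
\[
\int\dist(G,Z)^2|P|^2\le C\delta^2 .
\]
\end{prop}
\begin{proof}
Let $s=K\delta\le\frac18$, where $K=K(k)$ is to be chosen. Call $a\in\R^3$ heavy if $E_\p(G^{-1}B_{2s}(a))>\eps_0$. A maximal $4s$-separated set of heavy points has at most $4\pi k/\eps_0$ elements. Let $Z$ consist of such a set together with $\bar G$.

No point of $V=\{\dist(\cdot,Z)\ge4s\}$ is heavy. Cover $V$ by balls $B_s(a_i)$, with $a_i\in V$, whose doubles have bounded overlap. Lemma \ref{lemma:ms}, applied to cutoffs on the doubled balls, gives
\[
E_\p(G^{-1}V)\le C\frac{\delta^2}{s^2}\sum_i|G^{-1}B_{2s}(a_i)|\le\frac C{K^2}.
\]
Fix $K$ so that this is at most $\eps_0$.

Now let $\chi=(\dist(\cdot,Z)-4s)_+$. By \eqref{bounded}, there is a partition of unity on the image of $G$ consisting of at most $C$ functions $\zeta_i$, each supported in a ball of radius $\frac14$, with $\Lip(\zeta_i\chi)\le C$. Lemma \ref{lemma:ms} applies to each $\zeta_i\chi$, so $\|\chi(G)P\|\le C\delta$. Since $\dist(\cdot,Z)\le\chi+4K\delta$, we are done.
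\end{proof}

\subsection{The degree computation}
The next lemma is an instance of the Federer--Fleming projection argument \cite{ff}.

\begin{lemma}\label{lemma:degree}
Every Lipschitz map $v:S^2\to\R^3$ satisfies
\[
\dist\Big(\int_{\{|v|\ge1/2\}}\A(v),\,4\pi\Z\Big)\le C\int_{\{|v|<1/2\}}|v_1\times v_2| .
\]
\end{lemma}
\begin{proof}
Almost every $b\in B_{1/4}(0)$ lies outside the image of $v$. For such $b$, modify $v$ on $\{|v|<\frac12\}$ by projecting it radially from $b$ onto $\p B_{1/2}(0)$. The new map $v^b$ is Lipschitz and nowhere zero, so $\int\A(v^b)\in4\pi\Z$. On $\{|v|<\frac12\}$ we have $|\A(v^b)|\le C|v-b|^{-2}|v_1\times v_2|$. Average over $b$.
\end{proof}

\begin{thm}[Pre-\L ojasiewicz estimate]\label{thm:preloj}
We have
\[
\dist(E_\p,4\pi\Z)=\dist(E_\dbar,4\pi\Z)\le C\delta\Big(\delta+\min\{\|F-\bar F\|,\|G-\bar G\|\}\Big).
\]
\end{thm}
\begin{proof}
The equality holds because $E_\p-E_\dbar\in4\pi\Z$. By symmetry it suffices to prove the bound with $\|G-\bar G\|$. Adding opposite constants to $F$ and $G$, we may assume that $\bar G=0$. Let $Z\ni0$ be as in Proposition \ref{prop:centers}.

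We first construct a Lipschitz map of rank at most one which fixes $Z$. A random unit vector $e$ satisfies $|e\cdot x|<t|x|$ with probability $t$, for $x\neq0$ and $t\le1$. So we can choose $e$ with $|e\cdot(z-z')|\ge(\#Z)^{-2}|z-z'|$ for all $z,z'\in Z$. There is then a piecewise linear path $\gamma:\R\to\R^3$ with $\gamma(e\cdot z)=z$ for $z\in Z$ and $\Lip(\gamma)\le C$. Put
\[
\psi(x)=(e\cdot x)\max_{z\in Z\setminus\{0\}}\Big(1-\frac{2|x-z|}{|z|}\Big)_+ ,
\]
with $\psi=0$ if $Z=\{0\}$. Then $\Lip(\psi)\le4$, and $\gamma\circ\psi$ fixes $Z$. Define
\[
H=\gamma(\psi(G)),\qquad w=G-H,\qquad v=u-w=F+H,\qquad \zeta=dH-\xi .
\]
Thus $dv=P+\zeta$, $dw=Q-\zeta$, and $H_1\times H_2=0$ almost everywhere. Also
\begin{equation}\label{preloj:w}
|w|\le C\dist(G,Z)\le C|G|.
\end{equation}

Next we expand $\A(v)$. Let
\[
\mathcal R=|w|^2|P|^2+|w||P||\zeta|+\delta|dH|+\delta^2 .
\]
We have
\[
v_1\times v_2=e_\p u+(P_1\times\zeta_2+\zeta_1\times P_2)+O(\delta|dH|+\delta^2),
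\]
and the dot product of the middle term with $u$ is $\LA P,\zeta\RA$. On $\{|v|\ge\frac12\}$ we have $|v|^{-3}v=u+O(|w|)$ and $|v|^{-3}v\cdot u=1+2u\cdot w+O(|w|^2)$. On this set, therefore,
\begin{equation}\label{preloj:expansion}
\A(v)=e_\p+2e_\p\,u\cdot w+\LA P,\zeta\RA+O(\mathcal R).
\end{equation}
On $\{|v|<\frac12\}$ we have $|w|>\frac12$, so $|v_1\times v_2|$ and every term on the right of \eqref{preloj:expansion} are $O(\mathcal R)$. By \eqref{divcurl} and \eqref{algebra},
\[
\int2e_\p\,u\cdot w=\frac12\int\T\cdot w+\int\LA P,dw\RA=\frac12\int\T\cdot w-\int\LA P,\zeta\RA .
\]
The terms $\LA P,\zeta\RA$ cancel, and Lemma \ref{lemma:degree} yields
\[
\dist\Big(E_\p+\frac12\int\T\cdot w,\ 4\pi\Z\Big)\le C\int\mathcal R .
\]

It remains to estimate the errors. By \eqref{preloj:w} and Proposition \ref{prop:centers},
\[
\Big|\int\T\cdot w\Big|\le C\delta\|G\|,\qquad \int\big(|w|^2|P|^2+|w||P||\xi|\big)\le C\delta^2 .
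\]
We have $|dH|\le C|dG|$, and $H$ vanishes outside the sets $A_z=\{|G-z|<|z|/2\}$, for $z\in Z\setminus\{0\}$. On $A_z$ we have $|w|\le C|z|$ and $|G|\ge|z|/2$; in particular $|z||A_z|^{1/2}\le2\|G\|$. Lemma \ref{lemma:repulsion} and Corollary \ref{cor:area} now give
\[
\int_{A_z}\big(|w||P|+\delta\big)|dH|\le C\delta\,(|z|+\delta)\,|A_z|^{1/2}\le C\delta(\|G\|+\delta).
\]
Summing over $z$ finishes the proof.
\end{proof}

\section{Estimates on the potentials}\label{sec:potentials}

In this section and the next, $m=E_\dbar/4\pi$ and $q$ is the integer nearest to $m$. This agrees with \eqref{qdef} when $\deg u\ge0$. By Theorem \ref{thm:preloj} and \eqref{bounded}, $|m-q|\le C\delta$. Consequently
\begin{equation}\label{mq}
c\,t^q\le t^m\le Ct^q\qquad\text{whenever }|\log t|\le C\ell ,
\end{equation}
and similarly for the exponents $2/m$ and $2/q$ if $q\ge1$. Let
\[
U(x)=\frac1{4\pi}\int g(x,y)\,e_\dbar(y)\,dV_y,\qquad\text{so that}\quad U\ge0,\quad 2\Delta U=m-e_\dbar .
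\]
For $a\in\R^3$, let $\phi_a=\frac12\log(|G-a|^2+\delta^2)$. We measure the typical oscillation of $G$ by
\[
N=\min_{a\in\R^3}\exp\bar\phi_a .
\]
The minimum is attained at a point $a_0$ in the convex hull of the image of $G$. Hence $|G-a_0|\le C$ and $\delta\le N\le C$.

\subsection{Upper bound on $G$}

\begin{prop}\label{prop:upper}
We have $\|\phi_a-\bar\phi_a\|_{L^1}\le C$ for all $a$, and
\begin{equation}\label{upper:pointwise}
|G-a_0|\le CNe^U .
\end{equation}
If $q\ge1$, then for all $s>0$,
\begin{equation}\label{upper:distribution}
|\{|G-a_0|>s\}|\le C(N/s)^{2/q}.
\end{equation}
In particular, $\|G-\bar G\|\le CN^{1/q}$ if $q\ge2$, and $\|G-\bar G\|\le CN\sqrt\ell$ if $q=1$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lemma:liyau} with $h=\delta$. Then $\|\mathcal E\|\le C$ and $|X|\le C$, so \eqref{liyauL1} gives the first claim. Also, \eqref{liyau} and \eqref{green} give $\phi_a\le\bar\phi_a+U+C$, which implies \eqref{upper:pointwise}.

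By comparison with a cap centered at $y$, the mean of $g(\cdot,y)$ over a set $A$ is at most $\frac12\log(C/|A|)$. So the mean of $U$ over $A$ is at most $\frac m2\log(C/|A|)$. Taking $A=\{|G-a_0|>s\}$ and using \eqref{upper:pointwise}, we find $|A|\le C(N/s)^{2/m}$. Only the range $N\le s\le C$ is at issue, and there we may replace $m$ by $q$. The last claims follow by integrating \eqref{upper:distribution} against $s\,ds$ over this range.
\end{proof}

\subsection{Lower bound along curves}

\begin{prop}\label{prop:lower}
Suppose that $q\ge2$. Every compact smooth arc or closed curve $\Gamma\subset S^2$ of diameter $r>0$ satisfies
\[
\int_\Gamma(|Q|+\delta)\ge cNr^q\min\Big\{r^{-1/2},\ \inf_\Gamma e^U\Big\}\ge c'Nr^q .
\]
\end{prop}
\begin{proof}
Denote the left side by $h_0$, and note that $h_0\ge\delta r$. We may assume that $h_0\le Nr^{3/2}$, since otherwise the claim is clear. Then $r\ge c\delta^2$, so \eqref{mq} applies to $r$.

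Let $x_0\in\Gamma$ be an endpoint of a diameter. We use Lemma \ref{lemma:liyau} with
\[
a=G(x_0),\qquad h=h_0\tau^{5/4},\qquad \tau(x)=\big(1+|x-x_0|^2/r^2\big)^{1/2}.
\]
The function $f=|x-x_0|^2$ satisfies $\Delta f=4-2f$ and $|df|^2=4f-f^2$. This gives $\Delta\log(r^2+f)\ge-1$, and so $\Delta\log h\ge-1$. We also have $\delta/h\le r^{-1}\tau^{-5/4}$ and $|dh|/h\le C(r\tau)^{-1}$. Using the Cauchy--Schwarz inequality on the tension term, we deduce that
\begin{equation}\label{lower:errors}
\int(1+\log\tau)\,\mathcal E\le C,\qquad \|\delta/h\|_{2,1}\le C .
\end{equation}
In particular $\sup IX\le C$ and $\|\phi-\bar\phi\|_{L^1}\le C$. Since $h\ge\delta|x-x_0|$, we have $\phi\ge\phi_a-g(\cdot,x_0)$. Since $|G-a|\le Ch_0$ on $\Gamma$, we conclude that
\begin{equation}\label{lower:ends}
\bar\phi\ge\log N-C,\qquad \sup_\Gamma\phi\le\log h_0+C .
\end{equation}

Follow $\Gamma$ from $x_0$ to the other endpoint of the diameter. For $0\le t\le r$, let $x_t$ be the first point at distance $t$ from $x_0$, and put $V(x)=\frac1r\int_0^rg(x,x_t)\,dt$. From $\big|t-|x-x_0|\big|\le|x-x_t|\le2r\tau$ we obtain a universal constant $C_0$ such that
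\[
\eta:=\log(1/r)+C_0-V\qquad\text{satisfies}\qquad 0\le\eta\le C_0+\log\tau .
\]
Now use \eqref{green}, the identity $\int\dv\theta=0$, \eqref{liyau}, and \eqref{lower:errors}:
\begin{equation}\label{lower:jensen}
\begin{split}
\frac1r\int_0^r\phi(x_t)\,dt-\bar\phi&\ge\frac1{2\pi}\int\eta\,\dv\theta-C\\
&\ge m\log r+\inf_\Gamma U-\int\eta\,\frac{h^2}{R^2}-C .
\end{split}
\end{equation}

We claim that the last integral is bounded. We have $\eta\le C\log(4/r)$ and $h\le Ch_0r^{-5/4}\le CNr^{1/4}$. By \eqref{lower:ends},
\[
h/R\le\min\{1,\ Cr^{1/4}e^{\bar\phi-\phi}\}.
\]
Where $|\phi-\bar\phi|\le\frac18\log(4/r)$, this gives $\eta h^2/R^2\le Cr^{1/4}\log(4/r)\le C$. Elsewhere $\eta h^2/R^2\le C|\phi-\bar\phi|$, which is bounded in $L^1$. This proves the claim.

The proposition follows from \eqref{lower:ends}, \eqref{lower:jensen}, and \eqref{mq}.
\end{proof}

\subsection{Upper bound on $F$}\label{ss:F}
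Let $b^i$ be a median of the component $F^i$, and let $v$ be any of the six functions $(\pm(F^i-b^i))_+$. The sum of their $L^2$ norms bounds $\|F-\bar F\|$. We have $0\le v\le C$, and $\Omega_s=\{v>s\}$ has area at most $2\pi$ for $s>0$.

For almost every $s>0$, the boundary of $\Omega_s$ is a finite disjoint union of smooth closed curves $\Gamma_j$, and
\begin{equation}\label{isoperimetric}
|\Omega_s|\le\pi\sum_j(\diam\Gamma_j)^2 .
\end{equation}
Indeed, we may assume that the right side is less than $2\pi$. Each $\Gamma_j$ then bounds a disk of area at most $\pi(\diam\Gamma_j)^2$. Any two of these disks are nested or disjoint, so the complement of their closures is connected. Its area exceeds $2\pi$, so it does not meet $\Omega_s$.

\begin{prop}\label{prop:F}
Suppose that $q\ge2$, and let $\Lambda=(\delta/N)^{1/(q-1)}\in[c\delta,1]$.

\smallskip\noindent
(a) If $q\ge3$, then $\|F-\bar F\|\le C\Lambda$.

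\smallskip\noindent
(b) If $q=2$, then $\|F-\bar F\|\le C\Lambda\sqrt{\log(e/\Lambda)}$ and $\|v\|_{2,1}\le C\Lambda\ell$.
\end{prop}
\begin{proof}
Let $\delta^2\le s\le C$ and $A_s=\{s<v<2s\}$. Test $\dv P^i$, which is bounded in $L^1$, against $\min\{(v-s)_+,s\}$. This gives $\int_{A_s}|dv|^2\le C(s+\delta^2)\le Cs$. Together with Lemma \ref{lemma:repulsion}, we obtain
\begin{equation}\label{F:slab}
\int_{A_s}|dv|\le C\sqrt s\,|\Omega_s|^{1/2},\qquad \int_{A_s}|dv|\Big(1+\frac{|Q|}\delta\Big)\le C|\Omega_s|^{1/2}.
\end{equation}
For any $\mu>0$ we have $r^2\le\mu r+\mu^{2-q}r^q$. By \eqref{isoperimetric} and Proposition \ref{prop:lower}, for almost every $t$,
\[
|\Omega_t|\le C\int_{\p\Omega_t}\Big(\mu+\mu^{2-q}\Lambda^{q-1}\Big(1+\frac{|Q|}\delta\Big)\Big).
\]
Integrate over $s<t<2s$, using the coarea formula and \eqref{F:slab}:
\[
s|\Omega_{2s}|\le C\big(\mu\sqrt s+\mu^{2-q}\Lambda^{q-1}\big)|\Omega_s|^{1/2}.
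\]
If $q\ge3$, take $\mu=\Lambda s^{-1/4}$ and put $\beta=\frac34$. If $q=2$, let $\mu\to0$ and put $\beta=1$. In both cases,
\[
s^\beta|\Omega_{2s}|\le C\Lambda|\Omega_s|^{1/2}.
\]
For $s\le2\delta^2$ we have trivially $s^{2\beta}|\Omega_s|\le C\Lambda^2$. The finite number $M=\sup_ss^\beta|\Omega_s|^{1/2}$ therefore satisfies $M^2\le C\Lambda M+C\Lambda^2$. Hence
\[
|\Omega_s|^{1/2}\le C\min\{1,\Lambda s^{-\beta}\}.
\]
All the claims follow by integrating over $0<s\le C$.
\end{proof}

\section{Estimates in the borderline cases}\label{sec:borderline}

Propositions \ref{prop:upper} and \ref{prop:F} prove \eqref{idea2} for $q\ge3$. For $q=1$ we need a substitute for Proposition \ref{prop:lower}, and for $q=2$ we must remove a logarithm.

\subsection{The case $q=1$}

\begin{lemma}\label{lemma:bochner}
The function $f=e^{-2U}|Q|$ satisfies
\[
\|df\|^2+\int e_\p f^2\le(m-1)\|f\|^2+C\delta^2 .
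\]
\end{lemma}
\begin{proof}
Let $\varsigma$ be a smooth section of a Hermitian holomorphic line bundle over $S^2$. The Bochner--Kodaira identity states that
\[
\int|\nabla\varsigma|^2=2\int|\dbar\varsigma|^2+\int\Theta|\varsigma|^2,
\]
where the curvature is $\Theta=-\Delta\log|\varsigma_0|$ for any local holomorphic frame $\varsigma_0$.

Give $u^*TS^2$ the pullback connection and the complex structure $-u\times$. Then $Q$ is a section of the line bundle $\mathrm{Hom}_\C(TS^2,u^*TS^2)$, whose curvature is $-1-e_\p+e_\dbar$. The tangential part of \eqref{divcurl} gives $|\dbar Q|\le C|\T|$. Keep the holomorphic structure and multiply the norm by $e^{-2U}\le1$. This adds $2\Delta U$ to the curvature, which becomes $m-1-e_\p$. Apply the identity in the new metric, and use Kato's inequality.
\end{proof}

\begin{prop}\label{prop:q1}
If $q=1$, then $\min\{\|F-\bar F\|,\|G-\bar G\|\}\le C\delta\ell$.
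\end{prop}
\begin{proof}
Since $|m-1|\le C\delta$, Lemma \ref{lemma:bochner} and Poincar\'e's inequality give
\begin{equation}\label{q1:bochner}
\|df\|^2+\int e_\p f^2\le C(\delta^2+\delta\bar f^{\,2}).
\end{equation}
Let $K=K(k)\ge1$ be a large constant, to be fixed in the second case below.

\smallskip\noindent\emph{Case 1: $\bar f\le K\delta\sqrt\ell$.}
Then $\|f\|\le CK\delta\sqrt\ell$. Among $4k$ disjoint caps of a fixed radius $2r=2r(k)$, there is one with $E_\dbar\le\pi$. Let $D$ be the concentric cap of radius $r$. On $D$, the function $4U$ is at most $C$ plus the integral of $g$ against a probability measure. Jensen's inequality therefore gives $\int_De^{4U}\le C$. Hence
\[
\int_D|dG|\le C\|f\|+C\delta\le CK\delta\sqrt\ell .
\]
Let $a$ be the mean of $G$ over $D$. By the inequalities of Poincar\'e and Jensen, the mean of $\phi_a$ over $D$ is at most $\log(CK\delta\sqrt\ell)$. Proposition \ref{prop:upper} then gives first $N\le CK\delta\sqrt\ell$, and next $\|G-\bar G\|\le CK\delta\ell$.

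\smallskip\noindent\emph{Case 2: $\bar f>K\delta\sqrt\ell$.}
For $\delta_0$ small in terms of $K$, the right side of \eqref{q1:bochner} is at most $C\bar f^{\,2}/(K^2\ell)$. Let $S=\{f\le\bar f/2\}$. For $K$ large, \eqref{trudinger} and \eqref{q1:bochner} give
\begin{equation}\label{q1:S}
|S|\le C\delta^4,\qquad \|dF\|_{L^2(S^2\setminus S)}\le\frac C{K\sqrt\ell}.
\end{equation}
Put $M=\|F-\bar F\|$; we may assume that $M\ge\delta$. Solve $\Delta\psi=F-\bar F$ with $\|\psi\|_{W^{2,2}}\le CM$. By \eqref{Hsystem} and the identity $2F_1\times F_2\,dV=d((F-\bar F)\times dF)$,
\[
M^2=-\int\LA dF,d\psi\RA\le C\delta M+C\int|d\psi||F-\bar F||dF| .
\]
The integral over $S$ is at most $C\|d\psi\|_{L^4}|S|^{1/4}\le C\delta M$. By \eqref{trudinger}, \eqref{bounded}, and \eqref{q1:S}, the integral over the complement is at most
\[
\|d\psi\|_{L^\ell}\,\|F-\bar F\|_{L^{2\ell/(\ell-2)}}\,\|dF\|_{L^2(S^2\setminus S)}
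\le C\sqrt\ell\,M\cdot M^{1-2/\ell}\cdot\frac1{K\sqrt\ell}\le\frac CKM^2,
\]
where we used $M^{-2/\ell}\le\delta^{-2/\ell}=e^2$. For $K$ large we conclude that $M\le C\delta$.
\end{proof}

\subsection{The case $q=2$}
We need a variant of the usual $\eps$-regularity estimate for $Q$ (compare \cite[Lemma 3.1]{waldron}).

\begin{lemma}\label{lemma:epsreg}
There exists $\eps_1>0$ as follows. If $0<t\le1$ and $E_\dbar(D_t(x))\le\eps_1$, then for all $a\in\R^3$ and $2\le s<\infty$,
\[
t^{-2/s}\|Q\|_{L^s(D_{t/2}(x))}\le C_s\big(\delta+t^{-2}\|G-a\|_{L^2(D_t(x))}\big).
\]
\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff for $D_{t/2}(x)\subset D_t(x)$ with $|d\chi|\le C/t$. Put $M=\|\chi^2Q\|_{W^{1,2}}$ and $M'=t^{-1}\|\chi Q\|$. By \eqref{sobolev} and \eqref{divcurl},
\[
M\le C\big(\delta+M'+\|\chi^2|Q|^2\|\big),\qquad
\|\chi^2|Q|^2\|\le C\|d(\chi^2|Q|^2)\|_{L^1}\le C\sqrt{\eps_1}\,(M+M').
\]
For $\eps_1$ small, this gives $M\le C(\delta+M')$. Integration by parts gives
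\[
M'^2=t^{-2}\int\LA\chi^2Q,dG-\xi\RA\le CMt^{-2}\|G-a\|_{L^2(D_t(x))}+C\delta M'.
\]
So $M'$ and $M$ are both at most $C(\delta+t^{-2}\|G-a\|_{L^2(D_t(x))})$. Sobolev's inequality finishes the proof.
\end{proof}

\begin{prop}\label{prop:q2}
If $q=2$, then $\min\{\|F-\bar F\|,\|G-\bar G\|\}\le C\delta^{1/3}$.
\end{prop}
\begin{proof}
Put $\lambda=\delta^{1/3}$, and assume that both norms are at least $\lambda$. Recall that $\Lambda=\delta/N$. Propositions \ref{prop:upper} and \ref{prop:F} give
\begin{equation}\label{q2:sizes}
c\lambda^2\le N\le C\lambda^2\sqrt\ell,\qquad \Lambda\le C\lambda,\qquad \|F-\bar F\|\le C\lambda\sqrt\ell .
\end{equation}
By Corollary \ref{cor:area} and Chebyshev's inequality, the integral of $|dF|$ over $\{s<|F-\bar F|\le2s\}$ is at most $C\|F-\bar F\|$ for $s\ge\delta$. The integral over $\{|F-\bar F|\le\delta\}$ is at most $C\delta$. Summing over dyadic $s$, we get
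\begin{equation}\label{q2:PL1}
\|P\|_{L^1}\le C\lambda\ell^{3/2}.
\end{equation}
We shall show that $e_\dbar$ concentrates at one point, and that the repulsion estimate improves from $L^{2,\infty}$ to $L^2$ away from that point.

\smallskip\noindent\emph{Step 1: concentration.}
Let $A=\{|G-a_0|>1/\ell\}$. By \eqref{upper:distribution}, $\lambda^2\le\|G-a_0\|^2\le CN/\ell+C|A|$. So $|A|\ge c\lambda^2$, by \eqref{q2:sizes}. On $A$, \eqref{upper:pointwise} gives $U\ge2\log(1/\lambda)-C\log\ell$.

Define $U'$ like $U$, but with the kernel $\min\{g,\log(2/\lambda)\}$. Then $U-U'\ge0$ has integral at most $C\lambda^2$, so $U(y)\le U'(y)+C$ at some point $y\in A$. Fix this point, and write $4\pi\eps=E_\dbar(S^2\setminus D_{\sqrt\lambda}(y))$. Since
\[
U'(y)\le m\log(2/\lambda)-\tfrac\eps2\log(1/\lambda),
\]
we obtain $\eps\le C\ell^{-1}\log\ell$. By decreasing $\delta_0$, we can make $\eps$ as small as we wish. Set
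\[
\rho(x)=|x-y|,\qquad r_0=\lambda^{1/10},\qquad r_1=\ell^{-2},
\]
so that $4\sqrt\lambda\le r_0\le r_1/2$. As $m-\eps\ge1$, we have
\begin{equation}\label{q2:Ularge}
e^U\ge\frac2{3r_1}\qquad\text{on }D_{2r_1}(y).
\end{equation}

\smallskip\noindent\emph{Step 2: bounds on $Q$.}
Let $D$ be a cap of radius $r_0/2$ centered in $\{\rho\ge r_0\}$. For $x\in D$,
\[
g(x,x')\le\log\frac8{r_0}+\log_+\frac{r_0}{4|x-x'|},
\]
and the last term vanishes for $x'\in D_{\sqrt\lambda}(y)$. Since $2\eps\le1$, Jensen's inequality and \eqref{mq} give $\int_De^{2U}\le Cr_0^{-2}$. Hence $\|G-a_0\|_{L^2(D)}\le CN/r_0$ by \eqref{upper:pointwise}. Applying Lemma \ref{lemma:epsreg} on at most $Cr_0^{-2}$ such caps, we find
\begin{equation}\label{q2:Q}
\|Q\|_{L^s(\{\rho\ge r_0\})}\le C_sNr_0^{-3}.
\end{equation}
In particular, $\|Q\|^2_{L^4(\{\rho\ge r_0\})}\le C\ell\lambda^{17/5}\le C\delta$.

\smallskip\noindent\emph{Step 3: improved repulsion.}
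We claim that
\begin{equation}\label{q2:L2}
\int_{\{\rho\ge r_1\}}|P|^2|Q|^2\le C\delta^2 .
\end{equation}
Use a stereographic coordinate with $z(y)=\infty$. Then $\sigma=\rho^2/2$ and $|x-x'|=\sqrt{\sigma\sigma'}\,|z-z'|$, where primes denote values at $x'$. Consider the $\C^3$-valued cubic differential with coefficient $\Psi=\Phi\,Q(\p_z)$. We have $\p_{\bar z}(Q(\p_z))=\frac14\sigma^2(\dv Q-i\,{*dQ})$. So \eqref{divcurl} and \eqref{hopf} give
\[
|\Psi|=\tfrac14\sigma^3|P||Q|^2,\qquad |\Psi_{\bar z}|\le C\sigma^4S,\qquad S:=(|\T|+|Q|^2)|P||Q|+|\T||Q|^2 .
\]
Let $\chi$ be a cutoff with $\chi=0$ on $\{\rho\le r_0\}$, $\chi=1$ on $\{\rho\ge2r_0\}$, and $|d\chi|\le C/r_0$. Cauchy's formula for $\chi\Psi$, rewritten on the sphere, gives
\begin{equation}\label{q2:cauchy}
\chi|P||Q|^2(x)\le C\int\Big(\frac{\rho'}\rho\Big)^5\,\frac{\big(\chi S+|d\chi||P||Q|^2\big)(x')}{|x-x'|}\,dV_{x'} .
\end{equation}
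Let $W=\min\{1,\rho/r_1\}^5$ and $J=\int\chi W|P|^2|Q|^2$. Multiply \eqref{q2:cauchy} by $W|P|$ and integrate, to obtain
\begin{equation}\label{q2:J}
J\le C\int\mathcal K\,\big(\chi S+|d\chi||P||Q|^2\big),\qquad
\mathcal K(x')=\rho'^{\,5}\int\frac{|P(x)|\,dV_x}{\max\{\rho,r_1\}^5\,|x-x'|}.
\end{equation}
Split the last integral at $|x-x'|=r_1/2$. By \eqref{lorentz}, \eqref{bounded}, and \eqref{q2:PL1},
\[
\mathcal K\le CW\|P\|_{2,1}+C\rho^5r_1^{-6}\|P\|_{L^1}\le CW .
\]
The $L^4$ bound of Step 2 then gives $\int\mathcal K\chi S\le C\delta\sqrt J+C\delta^2$.

On the support of $d\chi$ we use instead $\mathcal K\le Cr_0^5r_1^{-5}IP$. Interpolating between the two bounds on $I$ in \eqref{lorentz} gives $\|IP\|_{L^{25/12}}\le C\|P\|_{L^1}^{24/25}$. Lemma \ref{lemma:repulsion} gives $\||P||Q|\|_{L^{100/51}}\le C\delta$. Using H\"older's inequality and \eqref{q2:Q} with $s=100$, we get
\[
\int\mathcal K|d\chi||P||Q|^2\le Cr_0^4r_1^{-5}\cdot(\lambda\ell^{3/2})^{24/25}\cdot\delta\cdot Nr_0^{-3}\le C\ell^{12}\lambda^{3/50}\delta^2\le C\delta^2 .
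\]
Thus \eqref{q2:J} gives $J\le C\delta\sqrt J+C\delta^2$, which proves \eqref{q2:L2}.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $W_1$ equal $1$ on $\{\rho\ge r_1\}$ and $1/\ell$ elsewhere. Every smooth closed curve $\Gamma$ satisfies
\begin{equation}\label{q2:curves}
N(\diam\Gamma)^2\le C\int_\Gamma W_1(|Q|+\delta).
\end{equation}
Indeed, if $\Gamma\subset D_{2r_1}(y)$, then the minimum in Proposition \ref{prop:lower} is at least $\ell/2$, by \eqref{q2:Ularge}. Otherwise, the component of $\Gamma\cap\{\rho\ge r_1\}$ containing a point farthest from $y$ has diameter at least $\frac14\diam\Gamma$, and we apply Proposition \ref{prop:lower} to this component.

Let $v$ be as in \S\ref{ss:F}. By \eqref{isoperimetric}, \eqref{q2:curves}, and the coarea formula,
\[
N\|v\|^2=2N\int_0^\infty s|\Omega_s|\,ds\le C\int W_1\,v\,(|P|+\delta)(|Q|+\delta)\le C\delta\|v\|+\frac{C\delta}\ell\|v\|_{2,1}.
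\]
In the last step we used \eqref{q2:L2} on $\{\rho\ge r_1\}$ and Lemma \ref{lemma:repulsion} on the complement. Proposition \ref{prop:F}(b) now gives $\|v\|^2\le C\Lambda\|v\|+C\Lambda^2$. Hence $\|F-\bar F\|\le C\Lambda\le C\lambda$.
\end{proof}

\section{Main theorems}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:loj} and Corollary \ref{cor:loj}}
Replacing $u$ by $-u$ if necessary, assume that $\deg u\ge0$. Then
\[
|E(u)-4\pi n|=2\dist(E_\dbar,4\pi\Z)\le4\pi ,
\]
so we may assume that $\|\T(u)\|<\delta_0$. Smooth maps are dense in $W^{2,2}(S^2,S^2)$, and the energy, degree, and $L^2$ tension are continuous in this topology. So is $q$ when the tension is small, because $|m-q|\le C\delta_0<\frac14$. It therefore suffices to prove the estimates for smooth maps satisfying \eqref{standing}, with $\delta$ in place of $\|\T(u)\|$.

Let $M=\min\{\|F-\bar F\|,\|G-\bar G\|\}$. Theorem \ref{thm:preloj} gives
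\begin{equation}\label{main:pre}
|E(u)-4\pi n|\le C\delta(\delta+M).
\end{equation}
If $q\ge3$, Propositions \ref{prop:upper} and \ref{prop:F} give $M^{2q-1}\le C(\delta/N)\cdot N=C\delta$. If $q=2$, the same bound is Proposition \ref{prop:q2}. If $q=1$, Proposition \ref{prop:q1} gives $M\le C\delta\ell$. In each case, \eqref{main:pre} proves (a).

If $q=0$, then $m\le C\delta$. Lemma \ref{lemma:bochner} gives $\|f\|_{W^{1,2}}\le C\delta$, and Jensen's inequality gives $\|e^{2U}\|_{L^4}\le C$. So $\|Q\|\le C\delta$, which is Topping's estimate. This completes (a).

Under the hypothesis of (b), one of $\|F-\bar F\|$ and $\|G-\bar G\|$ is at least $\kappa/2$. In the first case Proposition \ref{prop:F} gives $N\le C_\kappa\delta$, and then $\|G-\bar G\|\le C_\kappa\delta^{1/q}$ by Proposition \ref{prop:upper}. In the second case Proposition \ref{prop:upper} gives $N\ge c_\kappa$, and then $\|F-\bar F\|\le C_\kappa\delta^{1/(q-1)}\sqrt\ell$ by Proposition \ref{prop:F}. Either way $M\le C_\kappa\delta^{1/q}$, and (b) follows from \eqref{main:pre}.

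For the corollary, note that $\omega_q(t)\le Ct^{k/(k-1)}$ when $t\le1$, $2q\le k$, and $k\ge3$. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
We first treat degree zero. For $q=0$, the maps $u(x)=(\cos\lambda x_3,\sin\lambda x_3,0)$ satisfy $E(u)=\frac14\|\T(u)\|^2\to0$ as $\lambda\to0$.

For $q\ge1$ we place bubbles of degrees $q$ and $-q$, both of scale $\lambda\to0$, at opposite poles. Write $z=e^{t+i\vartheta}$ on the domain. In a stereographic coordinate $w$ on the target, let $u$ be given by $w=v(t)e^{iq\vartheta}$, where $v>0$ is even and tends to infinity with $|t|$. The symmetry $t\mapsto-t$ forces $\deg u=0$. The domain metric is $(dt^2+d\vartheta^2)/\cosh^2t$, so
\begin{align}
E(u)&=\frac{8\pi q}{1+v(0)^2}+8\pi\int_0^\infty\frac{(v'-qv)^2}{(1+v^2)^2}\,dt,\label{sharp:E}\\
\|\T(u)\|^2&=16\pi\int_0^\infty\Big(v''-q^2v-\frac{2v(v'^2-q^2v^2)}{1+v^2}\Big)^2\frac{\cosh^2t}{(1+v^2)^2}\,dt.\label{sharp:T}
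\end{align}

For $q\ge2$, take $v=2\lambda^q\cosh qt$. The map is smooth at the poles, since $1/w=\lambda^{-q}\bar z^q/(1+|z|^{2q})$. We have $v(0)=2\lambda^q$ and $v'-qv=-2q\lambda^qe^{-qt}$. So \eqref{sharp:E} gives
\begin{equation}\label{sharp:defect}
(16\pi q-o(1))\lambda^{2q}\le8\pi q-E(u)\le32\pi q\lambda^{2q}.
\end{equation}
Also $v''=q^2v$ and $v'^2-q^2v^2=-4q^2\lambda^{2q}$. Substituting $s=\lambda e^t$ in \eqref{sharp:T}, we get
\[
\|\T(u)\|^2\le C\lambda^{4q-2}\int_0^\infty\frac{s^{2q+1}\,ds}{(1+s^{2q})^4}\le C\lambda^{4q-2}.
\]
Thus $\omega_q(\|\T(u)\|)\le C\lambda^{2q}$, as required.

For $q=1$, put $T=\log(1/\lambda)$. Fix a smooth function $0\le\chi\le1$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Take
\[
v(t)=\lambda\big(e^t+\chi(t/T)e^{-t}\big)\qquad(t\ge0),
\]
extended evenly. The map is again smooth. Since $|v'-v|\le(2+C/T)\lambda e^{-t}$, the bounds \eqref{sharp:defect} still hold. The integrand in \eqref{sharp:T} vanishes for $t\ge T/2$. For $0\le t\le T/2$ we have
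\[
|v''-v|\cosh t\le C\lambda/T,\qquad |v(v'^2-v^2)|\cosh t\le C\lambda^3e^{2t}\le C\lambda^2 .
\]
Hence $\|\T(u)\|^2\le C\lambda^2/T$ and $\omega_1(\|\T(u)\|)\le C\lambda^2$. For every $q\ge1$ the tension is nonzero, because $E(u)\notin4\pi\Z$.

To reach other degrees, we attach bubbles at negligible cost. Given a smooth map, choose stereographic coordinates with $w(0)=0$. Multiply $w$ by a fixed smooth function of $\log|z|/\log\mu$ which vanishes for $|z|\le\mu^2$ and equals $1$ for $|z|\ge\mu$. This changes the map by $O(|\log\mu|^{-1/2})$ in $W^{2,2}$ as $\mu\to0$. So, at arbitrarily small cost, we may assume that $w=0$ on a disk about $0$.

On that disk set $w=\eps\zeta(z)/z$, where $\zeta$ is a fixed cutoff equal to $1$ near $0$. The degree rises by one; using $\bar z$ instead lowers it by one. As $\eps\to0$, the tension changes by $O(\eps)$ in $L^2$ and the added energy tends to $4\pi$. Perform this operation $|j|$ times on each of the maps above, with errors much smaller than its tension and its energy defect. This gives the required sequence. \qed

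\subsection{Proof of Theorem \ref{thm:flow}}
We follow Simon's argument \cite{simon}, as in \cite{toppingrigidity,waldron}. Write $E(t)=E(u(t))$ and $\T=\T(u(t))$. Away from the finitely many singular times, $E'=-\|\T\|^2$. By Corollary \ref{cor:loj}, $\|\T\|\ge c\dist(E,4\pi\Z)^{1-1/k}$. Since $E$ is monotone, changing variables on each interval of smoothness gives
\[
\int_{t_1}^{t_2}\|\T\|\,dt\le C\int_{E(t_2)}^{E(t_1)}\dist(s,4\pi\Z)^{\frac1k-1}ds\le C\big(E(t_1)-E(t_2)\big)^{1/k}.
\]
This is (a). In particular, $u(t)$ converges in $L^2$ to a map $u_\infty$.

From now on $t$ is beyond the last singular time, and constants may depend on the solution. The degree is constant, and there are times $t_i\to\infty$ at which $\|\T\|\to0$. By Theorem \ref{thm:loj}, $E(t)$ decreases to $4\pi n$, where $n=|\deg u|+2q$ for some integer $q\ge0$. Hence $q(u(t))=q$ for large $t$. Let $\mathcal D(t)=E(t)-4\pi n$. If $\mathcal D$ vanishes at a finite time, the flow is stationary afterwards, so we may assume that $\mathcal D>0$.

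For $q\ge2$, Theorem \ref{thm:loj} gives $\|\T\|\ge c\mathcal D^{1-\frac1{2q}}$. Thus $\mathcal D'\le-c\mathcal D^{2-\frac1q}$, so $\mathcal D\le Ct^{-\frac q{q-1}}$, and
\[
\|u(t)-u_\infty\|\le\int_t^\infty\frac{-\mathcal D'}{\|\T\|}\le C\mathcal D(t)^{\frac1{2q}}\le Ct^{-\frac1{2q-2}} .
\]
For $q=1$ we get $\mathcal D'\le-c\mathcal D/\log(1/\mathcal D)$, so $\mathcal D\le Ce^{-c\sqrt t}$. For $q=0$ we get $\mathcal D\le Ce^{-ct}$. In these two cases the $L^2$ rate follows, with a smaller $c$, by summing the bounds $\int_t^{t+1}\|\T\|\le\mathcal D(t)^{1/2}$.

For a smooth function $\varphi$ on $S^2$, the flow equation gives
\[
\Big|\frac d{dt}\int\varphi\,|du|^2\Big|\le C\|\varphi\|_{C^1}\big(\|\T\|^2+\|\T\|\big),
\]
and the right side is integrable in time. So the energy measures converge weakly as $t\to\infty$. We identify the limit along the times $t_i$. By the energy identity \cite{dingtian,qing}, $u_\infty$ is harmonic, and the limit is $\frac12|du_\infty|^2dV$ plus finitely many atoms. The mass of each atom is a sum of energies of nonconstant harmonic spheres, hence a positive multiple of $4\pi$.

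Every point other than these atoms $z_j$ has a neighborhood on which the energy of $u(t)$ is eventually below the threshold in Struwe's $\eps$-regularity theorem \cite{struwe}. All derivatives of $u$ are therefore bounded as $t\to\infty$ on compact subsets of $S^2\setminus\{z_j\}$. On such sets, $u-u_\infty$ solves a homogeneous linear parabolic system whose coefficients are bounded with all their derivatives. Interior estimates give
\[
\|u(t)-u_\infty\|_{C^l(\Omega)}\le C\sup_{t-1\le s\le t}\|u(s)-u_\infty\|
\]
for large $t$, which completes the proof of (b). \qed

\end{document}
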